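# The converse theorem for Borcherds products for arbitrary even lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $L$ be any even lattice of signature $(n,2)$ with $n\ge 3$, or with $n=2$ and $L\otimes\mathbb Q$ not split. We prove that every meromorphic modular form whose divisor is a combination of Heegner divisors of $L$ is the Borcherds lift of a weakly holomorphic form for $L$ itself, with rational coefficients. An example shows that "rational" cannot in general be replaced by "integral". We also determine all linear relations among Heegner divisors, and the kernel of the Kudla–Millson lift.

## 1. Introduction

Let $(L,Q)$ be an even lattice of signature $(n,2)$. Put $V=L\otimes\mathbb Q$, $A=L'/L$ and $\kappa=1+n/2$, and let $r(V)$ be the Witt index. Throughout we assume
$$n\ge 3,\qquad\text{or}\qquad n=2\ \text{ and }\ r(V)\le 1. \tag{H}$$
Let $\mathbb D^+$ be the hermitian domain of $V$ and $\Gamma(L)\subset \mathrm O^+(L)$ the discriminant kernel. Fix a subgroup $\Gamma\subset\Gamma(L)$ of finite index. Let $X_\Gamma=\Gamma\backslash\mathbb D^+$, and let $\omega$ be the class of the bundle of modular forms of weight one. Modular forms on $\mathbb D^+$ may have rational weight and a multiplier system of finite order.

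The Heegner divisors are indexed by $I=\{(m,\beta):\beta\in A,\ m\in Q(\beta)+\mathbb Z,\ m>0\}$:
$$Z(m,\beta)=\sum_{\lambda\in\beta+L,\ Q(\lambda)=m}\lambda^\perp .$$
Let $S$ be the space of cusp forms of weight $\kappa$ for the Weil representation $\rho_L$. Let $M^!$ be the space of weakly holomorphic forms of weight $2-\kappa$ for its dual.

Suppose $f\in M^!$ has integral coefficients $c_f(m,\beta)$ for $m\le0$. Borcherds constructs a meromorphic modular form $\Psi(f)$ for $\Gamma(L)$ of weight $c_f(0,0)/2$ with divisor
$$Z(f)=\tfrac12\sum_{(m,\beta)\in I}c_f(-m,\beta)Z(m,\beta);$$
see [Bo98, Thm. 13.3] and [Br14, Thm. 1.1]. If $f$ has rational coefficients and $Z(f)$ is integral, put $\Psi(f)=\Psi(kf)^{1/k}$ for a sufficiently divisible $k$. The root exists because $\mathbb D^+$ is simply connected, and it is unique up to a constant.

Borcherds asked whether every modular form with such a divisor arises in this way ([Bo95, §17, Problem 10], [Bo98, Problem 16.10]).

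### Previous results

Write $U$ for the unimodular hyperbolic plane.

* Bruinier gave a positive answer for certain Hilbert modular surfaces [Br99], for $L$ splitting $U\oplus U$ [Br02, Thm. 5.12], and for $L$ splitting $U\oplus U(N)$ with $n\ge3$ [Br14, Thm. 1.2].
* After passing to a sublattice, he also treated lattices of Witt index 2 with $n\ge 3$ that split $U$ or have prime level [Br14, Cor. 1.3, Thm. 1.4].
* Stein [St] treated a class of lattices of square-free level with anisotropic discriminant form.
* The strongest result is Metzler's [Me]: the answer is positive if $L$ splits $U$ and either $n>3$, or $n=3$ and $r(V)=1$.

The results for lattices splitting $U$ rest on the injectivity of the Kudla–Millson lift on $S$. For general lattices this injectivity is false [Br14, §6.1].

### New results

**Theorem A.** *Let $L$ be any even lattice satisfying (H). Let $F\neq0$ be a meromorphic modular form for $\Gamma$ whose divisor is a linear combination of the $Z(m,\beta)$. Then $F$ is a constant multiple of $\Psi(f)$ for some $f\in M^!$ with rational coefficients. The denominator of the principal part of $f$ can be bounded in terms of $L$ alone. If $L$ splits $U$, the principal part is integral.*

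Denominators cannot be avoided in general.

**Theorem B.** *Let $L=II_{26,2}(2)$. The divisor of Borcherds' form $\Phi_{12}$ is a combination of Heegner divisors of $L$. It is not $Z(f)$ for any $f\in M^!$ with integral principal part.*

Hypothesis (H) omits two cases. For $n=1$ the converse theorem is false (see [Br14, §1]). For split $V$ of signature $(2,2)$ the Koecher principle fails and modular units appear (see [BK]).

A *principal part* is a finitely supported function $c:I\to\mathbb Q$ with $c(m,\beta)=c(m,-\beta)$. For $g=\sum b_g(m,\beta)q^m\mathfrak e_\beta\in S$ put
$$Z(c)=\tfrac12\sum_{i\in I}c(i)Z(i),\qquad \langle c,g\rangle=\sum_{i\in I}c(i)b_g(i).$$
Following [Br14], define
$$S^+=\{g\in S:\ \langle c,g\rangle=0\text{ whenever }Z(c)\text{ is the zero divisor}\}.$$
Lemma 2.1 describes this space by explicit equations.

**Theorem C.** *For a principal part $c$ the following are equivalent:*

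1. *$[Z(c)]\in\mathbb Q\omega$ in $\operatorname{Pic}(X_\Gamma)_{\mathbb Q}$;*
2. *$[Z(c)]\in\mathbb Q\omega$ in $H^2(X_\Gamma,\mathbb Q)$;*
3. *$\langle c,g\rangle=0$ for all $g\in S^+$;*
4. *$Z(c)=Z(f)$ for some $f\in M^!$ with rational coefficients.*

*In both groups, $\omega$ and the Heegner divisors span a space of dimension $1+\dim S^+$. The kernel of the Kudla–Millson lift $S\to H^2(X_\Gamma,\mathbb C)$ is the orthogonal complement of $S^+$.*

For $n\ge5$ these classes span $\operatorname{Pic}(X_{\Gamma(L)})_{\mathbb Q}$, by [BLMM] and [LY]. So the Picard rank is then $1+\dim S^+$ for every $L$.

**Corollary D.** *Let $F\ne0$ be a meromorphic modular form for a congruence subgroup of $\mathrm O^+(L)$. Suppose its zeros and poles lie on hyperplanes $\lambda^\perp$ with $\lambda\in V$. Then $F$ is a Borcherds product, in the sense of Theorem A, for some sublattice $kL$.*

### Method

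Intersecting with a hyperplane $x^\perp$ produces the numbers $\sum_{d\ge1}b_g(d^2m,d\beta)d^{-n}$. This step is a cohomological version of Metzler's cycle integrals [Me], and the modular forms that occur are Williams' Poincaré square series [Wi]. Two difficulties remain.

First, the component $d\beta$ moves with $d$. Schwagenscheidt [Sch] showed that Eisenstein series for the Weil representation become multiplicative after averaging over an orbit $\{\nu\beta\}$ against a Dirichlet character. We apply his twist to the components of a cusp form. This gives sharp coefficient bounds and, for $n=2$, Euler products at the edge of convergence. With these we remove the primes not dividing the level (§3).

Second, only those $(m,\beta)$ that come from primitive vectors of $L'$ are available, so the Möbius inversion of [Me, Wi] fails at the remaining primes. The equations defining $S^+$ are indexed by exactly the missing $(m,\beta)$. We show that the two sets of equations together form a discrete Dirichlet problem for a positive operator (§4). Uniqueness follows from a weighted estimate in the style of Combes and Thomas [CT].

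## 2. Primitive indices

Put $N=16|A|^2$. This is a square divisible by the level of $L$. For $i=(m,\beta)\in I$ and an integer $d\ge1$ write
$$|i|=m,\qquad di=(d^2m,d\beta).$$
Then $N|i|\in\mathbb Z$. A sum over $dj=i$ runs over the finitely many pairs $(d,j)$ with $j\in I$ and $dj=i$. The Möbius function is denoted by $\mu$. Every $g\in S$ satisfies $b_g(m,\beta)=b_g(m,-\beta)$.

The *index* of a vector $x\in L'$ of positive norm is $(Q(x),x+L)$. Let $R\subset I$ be the set of indices of vectors that are primitive in $L'$. If $x$ is primitive of index $i$, then
$$\operatorname{mult}_{x^\perp}Z(c)=\sum_{d\ge1}c(di). \tag{2.1}$$
If $L=L_0\oplus U$, then $R=I$. Indeed, if $y\in L_0'$ represents $\beta$, the vector $y+(1,m-Q(y))$ is primitive of index $(m,\beta)$.

Put
$$b_g^*(i)=\sum_{dj=i}\mu(d)\,b_g(j).$$
Let $t_i$ be the sum of the function $\sum_{dj=i}\mu(d)\mathbf 1_j$ and its image under $\beta\mapsto-\beta$. It is an integral principal part, and $\langle t_i,g\rangle=2b_g^*(i)$.

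**Lemma 2.1.** *The $t_i$ with $i\notin R$ span $\{c:Z(c)=0\}$. Hence*
$$S^+=\{g\in S:\ b_g^*(i)=0\text{ for all }i\in I\setminus R\}.$$

*Proof.* Let $Z^*(i)$ be the sum of the $x^\perp$ over primitive $x$ of index $i$. Then $Z(i)=\sum_{dj=i}Z^*(j)$, and Möbius inversion gives $Z(t_i)=Z^*(i)$ (compare [BM]). By triangularity in $|i|$, the $t_i$ with $i\in I/\pm$ form a basis of the principal parts. The divisors $Z^*(i)$ vanish for $i\notin R$. For $i\in R/\pm$ they are nonzero and have no common components. ∎

**Lemma 2.2.** *Let $i\in I$ and $(e,N)=1$. Then $i\in R$ if and only if $ei\in R$.*

*Proof.* For an indefinite integral form in at least four variables, local representations of a nonzero integer at all primes can be approximated at finitely many primes by a global representation [Ca, Ch. 9, Thm. 1.5]. Apply this to $NQ$ on $L'$, approximating at the primes that divide $N$ or $Nm$. At the other primes primitivity is automatic.

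Thus $(m,\beta)\in R$ if and only if, for every $p$, some vector of $\beta+L_p$ is primitive in $L'_p$ and has norm $m$. For $p\nmid N$ this always holds, since $L_p$ splits a hyperbolic plane. For $p\mid N$ the condition is unchanged by multiplication with the unit $e$. ∎

We use two standard facts.

* **Rationality** [McG]. The space $S$ has a basis with integral coefficients, and $M^!$ has a basis with rational coefficients. By Lemma 2.1, $S^+$ is therefore defined over $\mathbb Q$.
* **Duality** [Bo99, Thm. 3.1]. A principal part $c$ satisfies $c(m,\beta)=c_f(-m,\beta)$ for some $f\in M^!$ if and only if $\langle c,g\rangle=0$ for all $g\in S$. By rationality, $f$ can then be chosen with rational coefficients.

## 3. Twisted components

Fix $g=\sum g_\beta\mathfrak e_\beta\in S$ and write $b=b_g$.

There is a Dirichlet character $\epsilon$ modulo $N$ with the following property ([Shn, Prop. 1.6], [Bo00, Thm. 5.4]). If $\gamma\in\mathrm{SL}_2(\mathbb Z)$ is congruent to $\operatorname{diag}(a,d)$ modulo $N$, then
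$$g_\beta(\gamma\tau)=\epsilon(d)\,J_\kappa(\gamma,\tau)\,g_{a\beta}(\tau).$$
Here $J_\kappa$ is the usual automorphy factor of weight $\kappa$, formed with the theta multiplier if $n$ is odd. For $n=2$, $\epsilon$ is the character of $\mathbb Q(\sqrt{|A|})$. It is then trivial or belongs to a *real* quadratic field.

In analogy with [Sch], define for each character $\chi$ modulo $N$
$$g_{\beta,\chi}(\tau)=\sum_{\nu\in(\mathbb Z/N)^\times}\chi(\nu)\,g_{\nu\beta}(N\tau)=\sum_{k\ge1}a_{\beta,\chi}(k)q^k .$$
Since $N$ is a square, the transformation law shows that $g_{\beta,\chi}\in S_\kappa(\Gamma_0(N^2),\chi\epsilon)$. Orthogonality of characters gives
$$b(e^2m,e\beta)=\frac1{\varphi(N)}\sum_\chi\bar\chi(e)\,a_{\beta,\chi}(Nme^2)\qquad\text{for }(e,N)=1. \tag{3.1}$$

A *square class* is a coset of $\mathbb Q^{\times2}$ in $\mathbb Q_{>0}$.

**Lemma 3.1.** *For a square class $C$ and $\eta>0$, we have $b(i)\ll_{g,C,\eta}|i|^{n/4+\eta}$ whenever $|i|\in C$.*

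*Proof.* By (3.1) with $e=1$, it suffices to show $a_{\beta,\chi}(td^2)\ll d^{n/2+\eta}$ for fixed square-free $t$. For even $n$ this is Deligne's bound.

For odd $n$, put $k=(n+1)/2\ge2$. By the Shimura correspondence [Shm, Ci], there is a Dirichlet character $\psi$ such that
$$L(s-k+1,\psi)\sum_d a_{\beta,\chi}(td^2)d^{-s}$$
is the Dirichlet series of a cusp form of weight $2k$. Its coefficients are $O(d^{k-1/2+\eta})$ by Deligne's bound. Dividing by $L(s-k+1,\psi)$ preserves this estimate. ∎

Define
$$D_g(i,s)=\sum_{d\ge1}b(di)d^{-s},\qquad D_g^{N}(i)=\sum_{d\mid N^\infty}b(di)d^{-n},$$
where $d\mid N^\infty$ means that every prime factor of $d$ divides $N$. By Lemma 3.1, the first series converges absolutely for $\operatorname{Re}s>1+n/2$, and in particular for $\operatorname{Re}s>n$. The second series also converges absolutely.

For $n=2$ we need the following theorem of Ribet [Ri, §§3–4].

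**(CM)** A newform of weight 2 is not invariant under twisting by the character of a real quadratic field.

**Proposition 3.2.** *Let $i\in I$. If $\lim_{s\downarrow n}D_g(ei,s)=0$ for all $e$ prime to $N$, then $D_g^N(i)=0$.*

*Proof.* Let $y>\max(N,N|i|)$, and let $P_y$ be the product of the primes $p\le y$ that do not divide $N$. Then
$$D_y(s):=\sum_{(d,P_y)=1}b(di)d^{-s}=\sum_{e\mid P_y}\mu(e)e^{-s}D_g(ei,s)\longrightarrow0\qquad(s\downarrow n). \tag{3.2}$$
If $n\ge3$, the series converge absolutely at $s=n$, and letting $y\to\infty$ proves the claim.

Now let $n=2$. Let $\pi$ run over the finitely many pairs $(\chi,\lambda)$, where $\lambda$ is a system of Hecke eigenvalues away from $N$ in $S_2(\Gamma_0(N^2),\chi\epsilon)$. We also write $\pi$ for the associated unitary automorphic representation. Let $b_\pi(m,\beta)$ be $\varphi(N)^{-1}$ times the $Nm$-th coefficient of the $\lambda$-part of $g_{\beta,\chi}$. Then $b=\sum_\pi b_\pi$, and each $b_\pi$ satisfies Deligne's bound.

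If $d\mid N^\infty$ and all prime factors of $e$ exceed $y$, then (3.1) gives
$$b(dei)=\sum_\pi b_\pi(di)\,\bar\chi(e)\lambda(e^2).$$
Hence
$$D_y(s)=\sum_\pi\Big(\sum_{d\mid N^\infty}b_\pi(di)d^{-s}\Big)\mathcal L_{\pi,y}(s),\qquad 
\mathcal L_{\pi,y}(s)=\prod_{p>y}\sum_{k\ge0}\bar\chi(p)^k\lambda(p^{2k})p^{-ks}. \tag{3.3}$$

Let $\alpha_p,\alpha_p'$ be the roots of $X^2-\lambda(p)X+\chi\epsilon(p)p$, and put $Y=\bar\chi(p)p^{-s}$. The Euler factor at $p$ equals
$$\frac{1+\alpha_p\alpha'_pY}{(1-\alpha_p^2Y)(1-\alpha_p'^2Y)}=(1-p^{2-2s})\,L_p(s-1,\operatorname{Ad}\pi\otimes\epsilon).$$
It is positive for real $s\ge2$. Uniformly for $s>2$ we have
$$\log\mathcal L_{\pi,y}(s)=\sum_{p>y}x_p\,p^{1-s}+O(1/y),\qquad x_p=\epsilon(p)\Big(\frac{|\lambda(p)|^2}p-1\Big)\in[-3,3].$$
The error term extends continuously to $s=2$.

For partial $L$-functions,
$$L(s,\operatorname{Ad}\pi\otimes\epsilon)=L(s,(\pi\otimes\epsilon)\times\tilde\pi)/L(s,\epsilon).$$
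At $s=1$ the numerator has a simple pole if $\pi\otimes\epsilon\cong\pi$, and is otherwise finite and nonzero [JS, Sha]. By (CM), the pole occurs exactly when $\epsilon$ is trivial. So the quotient is always finite and nonzero at $s=1$.

It follows that $\sum x_pp^{1-s}$ has a finite limit as $s\downarrow2$. By Mertens' estimate for $\sum 1/p$, the function $t\mapsto\sum_{\log p\le t}x_p/p$ is slowly oscillating. The Tauberian theorem for such functions [Ha, Ch. VII] shows that $\sum x_p/p$ converges. By Abel's theorem,
$$\lim_{s\downarrow2}\log\mathcal L_{\pi,y}(s)=\sum_{p>y}\frac{x_p}p+O(1/y)\longrightarrow0\qquad(y\to\infty).$$
In (3.3), let first $s\downarrow2$ and then $y\to\infty$. By (3.2), we obtain $D_g^N(i)=0$. ∎

## 4. A uniqueness theorem

**Proposition 4.1.** *Let $g\in S^+$ and let $C$ be a square class. Suppose that $\lim_{s\downarrow n}D_g(i,s)=0$ for all $i\in R$ with $|i|\in C$. Then $b_g(i)=0$ for all $i\in I$ with $|i|\in C$.*

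*Proof.* Write $b=b_g$. Fix a positive integer $t$ prime to $N$. Let $J$ be the set of $i\in I$ such that $|i|\in C$ and the part of $N|i|$ prime to $N$ equals $t$. It suffices to show that $b=0$ on $J$.

The set $J$ is stable under the maps $i\mapsto di$ for $d\mid N^\infty$, and under taking preimages by these maps. Only the primes dividing $N$ vary in $N|i|$, so
$$\sum_{i\in J}|i|^{-\eta}<\infty\qquad\text{for every }\eta>0. \tag{4.1}$$

For functions $w$ on $J$ and $d\mid N^\infty$, define
$$(\sigma_dw)(i)=w(di),\qquad(\sigma_d^*w)(i)=\sum_{j:\ dj=i}w(j).$$
Put
$$B_s=\sum_{d\mid N}\mu(d)d^{-s}\sigma_d=\prod_{p\mid N}(1-p^{-s}\sigma_p),\qquad B=B_{n/2},$$
and let $B^*$ be defined like $B$, with $\sigma_d^*$ in place of $\sigma_d$.

The fibres of $i\mapsto di$ have at most $|A|$ elements. Hence $\|\sigma_d\|\le|A|^{1/2}$ on $\ell^2(J)$, *uniformly in $d$*. So $B$ has the bounded inverse $\sum_{d\mid N^\infty}d^{-n/2}\sigma_d$. Since $s\mapsto B_s$ is norm continuous, there are $\eta>0$ and $\delta>0$ such that
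$$\operatorname{Re}\,(B_{n/2-2\eta}w,\ B_{n/2+2\eta}w)_{\ell^2}\ge\delta\|w\|^2\qquad\text{for all }w\in\ell^2(J). \tag{4.2}$$

Now put
$$a(i)=|i|^{-n/4}b(i),\qquad u(i)=|i|^{-n/4}D_g^N(i)=\sum_{d\mid N^\infty}d^{-n/2}a(di).$$
By Lemma 3.1, both functions are $O(|i|^{\eta'})$ for every $\eta'>0$. Möbius inversion gives $Bu=a$.

If $i\in J\cap R$, then $u(i)=0$, by the hypothesis, Lemma 2.2 and Proposition 3.2.

If $i\in J\setminus R$, then
$$|i|^{n/4}(B^*a)(i)=\sum_{\substack{dj=i\\ d\mid N}}\mu(d)b(j)=\sum_{\substack{ej=i\\ (e,N)=1}}b_g^*(j)=0.$$
Indeed, each $j$ in the last sum lies outside $R$ by Lemma 2.2, so $b_g^*(j)=0$ by Lemma 2.1.

Thus $\bar u\cdot B^*Bu$ vanishes at every point of $J$. Put $w(i)=|i|^{-\eta}u(i)$. By (4.1), $w\in\ell^2(J)$ and the sums below converge absolutely. Using $B(|\cdot|^{\pm\eta}w)=|\cdot|^{\pm\eta}B_{n/2\mp2\eta}w$, we get
$$0=\sum_{i\in J}(B^*Bu)(i)\,|i|^{-2\eta}\,\overline{u(i)}
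=\sum_{i\in J}(Bu)(i)\,\overline{B(|\cdot|^{-\eta}w)(i)}
=(B_{n/2-2\eta}w,\ B_{n/2+2\eta}w)_{\ell^2}.$$
By (4.2), $w=0$. Hence $u=0$ and $a=Bu=0$. ∎

## 5. Cusp forms from intersection numbers

### Degrees

Let $M$ be an even lattice of signature $(l,2)$ and $W=M\otimes\mathbb Q$. Assume $l>r(W)$. Let $X_M$ be the Shimura variety of $\operatorname{GSpin}(W)$ for a neat level that preserves $\widehat M$ and acts trivially on $M'/M$. It is smooth, and in general disconnected.

Kudla's divisor $Z_M(m,\beta)$ on $X_M$ [Ku97] is given on the sheet of $h\in\operatorname{GSpin}(W)(\mathbb A_f)$ by $\sum\lambda^\perp$, summed over the $\lambda\in W\cap h(\beta+\widehat M)$ of norm $m$. Put
$$\Theta_M=-\omega\,\mathfrak e_0+\sum_{m>0,\ \beta}[Z_M(m,\beta)]\,q^m\mathfrak e_\beta,$$
a series with coefficients in $H^2(X_M,\mathbb Q)$.

The class $\omega$ extends to an ample class on the Baily–Borel compactification. For a divisor $Z$ on $X_M$ with closure $\bar Z$, define
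$$\delta_M(Z)=(\bar Z\cdot\omega^{l-1})/(\omega^l).$$
This depends only on the class of $Z$ in $H^2(X_M,\mathbb Q)$. To see this, suppose the class vanishes, and resolve the singularities of the compactification. There the closure of $Z$ is homologous to a combination of boundary divisors. The Baily–Borel boundary is empty or has dimension $r(W)-1\le l-2$, so these divisors have intersection zero with $\omega^{l-1}$.

We have $\delta_M(\omega)=1$. The same argument on a single component shows that $\omega$ is nonzero in its cohomology.

Let $\tilde\Gamma_\infty\subset\mathrm{Mp}_2(\mathbb Z)$ be the stabilizer of $\infty$. With $v=\operatorname{Im}\tau$, let
$$E_M(\tau,s)=\sum_{\gamma\in\tilde\Gamma_\infty\backslash\mathrm{Mp}_2(\mathbb Z)}(v^s\mathfrak e_0)\big|_{1+l/2,\rho_M}\gamma ,$$
continued meromorphically in $s$. The inequality $l>r(W)$ is Weil's convergence condition. Under it, Kudla's geometric Siegel–Weil formula ([Ku03], [Ku04, Thm. 4.1]) says that $E_M(\tau,s)$ is regular at $s=0$ and
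$$\delta_M(\Theta_M)=-E_M(\tau,0). \tag{5.1}$$
Kudla defines degrees by integrating powers of the Chern form. They agree with the intersection numbers above by [Mu].

### Connected components

By (H), all this applies to $M=L$. The identity component $X^\circ$ of $X_L$ is the quotient of $\mathbb D^+$ by a subgroup of finite index in $\Gamma(L)$, and $Z_L(i)$ restricts to $Z(i)$ on it. Put $Z_L(c)=\frac12\sum c(i)Z_L(i)$.

**Lemma 5.1.** *If $[Z(c)]=k\omega$ in $H^2(X_\Gamma,\mathbb Q)$, then $[Z_L(c)]=k\omega$ in $H^2(X_L,\mathbb Q)$.*

*Proof.* Pullback to a common finite cover is injective on rational cohomology, so the relation holds on $X^\circ$.

The variety $X_L$ and the divisors $Z_L(i)$ are defined over $\mathbb Q$. By the reciprocity law for the canonical model, $\operatorname{Aut}(\mathbb C)$ permutes the geometric components transitively (see [Ku97]). The canonical class $K_{X_L}$ equals $n\omega$.

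So the class of $Z_L(c)-\frac knK_{X_L}$ is defined over $\mathbb Q$ and is homologically trivial on one component. Conjugation preserves homological triviality, as one sees in $\ell$-adic cohomology. Hence the class is homologically trivial on every component. ∎

### The forms $h_x$

Call $x\in L'$ *admissible* if it is primitive, $Q(x)>0$, and the rational space $W=V\cap x^\perp$ satisfies $r(W)<n-1$. Write $(\cdot,\cdot)$ for the Petersson product.

**Proposition 5.2.** *Let $x$ be admissible of index $i=(m,\beta)$. There is a form $h_x\in S^+$ with the following properties.*

*(a) $\langle c,h_x\rangle=0$ whenever $[Z(c)]\in\mathbb Q\omega$ in $H^2(X_\Gamma,\mathbb Q)$.*

*(b) For every $g\in S$,*
$$(g,h_x)=2\,\Gamma(n/2)\,(4\pi m)^{-n/2}\lim_{s\downarrow n}D_g(i,s).$$

*Proof.* Let $M=L\cap W$ and $P=L\cap\mathbb Qx$. Let $\theta_P=\sum_{y\in P'}q^{Q(y)}\mathfrak e_y$, a modular form of weight $1/2$ for $\rho_P$. Define
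$$\downarrow\ :\ \mathbb C[M'/M]\otimes\mathbb C[P'/P]\to\mathbb C[A]$$
by sending $\mathfrak e_\lambda$ to $\mathfrak e_{\lambda+L}$ if $\lambda\in L'$, and to $0$ otherwise. This map intertwines the Weil representations [Br14, §3].

Choose the level of $X_M$ small enough that there is a natural map $\iota:X_M\to X_L$. The pullback formula (see [YZZ]) reads
$$\iota^*\Theta_L=\ \downarrow(\Theta_M\otimes\theta_P). \tag{5.2}$$
To recall why, write $\lambda=\lambda_W+y$ with $y\in\mathbb Qx$. The hyperplane $\lambda^\perp$ restricts to $\lambda_W^\perp$ if $Q(\lambda_W)>0$. It misses the subdomain if $\lambda_W\ne0$ and $Q(\lambda_W)\le0$. If $\lambda_W=0$, it contributes the normal bundle, whose class is $-\omega$.

Let $\ell_x=\delta_L-\delta_M\circ\iota^*$ and $h_x=\ell_x(\Theta_L)$. By (5.1) and (5.2),
$$h_x=\mathcal E(\tau,0)-E_L(\tau,0),\qquad \mathcal E(\tau,s):=\ \downarrow\big(E_M(\tau,s)\otimes\theta_P(\tau)\big).$$
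So $h_x$ is a holomorphic modular form. Since $\ell_x(\omega)=0$, it is a cusp form.

We have $\langle c,h_x\rangle=2\ell_x([Z_L(c)])$, so (a) follows from Lemma 5.1. Applying (a) to all $c$ with $Z(c)=0$ shows that $h_x\in S^+$.

Since $L'\cap\mathbb Qx=\mathbb Zx$, for large $\operatorname{Re}s$ we have
$$\mathcal E(\tau,s)=\sum_{\gamma\in\tilde\Gamma_\infty\backslash\mathrm{Mp}_2(\mathbb Z)}\Big(v^s\sum_{d\in\mathbb Z}q^{d^2m}\mathfrak e_{d\beta}\Big)\Big|_{\kappa,\rho_L}\gamma .$$
Unfolding gives $(g,E_L(\cdot,\bar s))=0$ and
$$(g,\mathcal E(\cdot,\bar s))=2\sum_{d\ge1}b_g(di)\int_0^\infty e^{-4\pi d^2mv}v^{s+\kappa-2}\,dv
=\frac{2\,\Gamma(s+n/2)}{(4\pi m)^{s+n/2}}\,D_g(i,n+2s).$$
Away from their poles, the Eisenstein series have moderate growth in $\tau$, locally uniformly in $s$. So both Petersson products continue meromorphically and are regular at $s=0$. The right side is holomorphic for $\operatorname{Re}s>0$. Letting $s\downarrow0$ gives (b). ∎

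**Proposition 5.3.** *The forms $h_x$, for admissible $x$, span $S^+$.*

*Proof.* Let $g\in S^+$ be orthogonal to all $h_x$. We show that $g=0$.

Call a square class *exceptional* if it contains $Q(x)$ for some $x\in V$ with $r(V\cap x^\perp)\ge n-1$. By Propositions 5.2(b) and 4.1, $b_g(i)=0$ unless $|i|$ lies in an exceptional class.

*Case $n\ge4$.* There are no exceptional classes, since all Witt indices are at most 2.

*Case $n=3$.* If $r(V\cap x^\perp)=2$, then $V\cap x^\perp$ is a sum of two hyperbolic planes, so $\det V$ determines the class of $Q(x)$. Hence $g$ is supported on at most one square class. By Lemma 3.1, the series $\sum_i|b_g(i)|^2|i|^{-s}$ then converges for $s>2$. If $g\ne0$, the Rankin–Selberg method gives it a pole at $s=\kappa=5/2$. So $g=0$.

*Case $n=2$.* Suppose an exceptional class exists. By (H), $V$ is then the sum of a hyperbolic plane and an anisotropic binary space $V_0$, and $\epsilon$ is nontrivial. By Witt cancellation, $V_0$ represents every exceptional class.

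Let $p\nmid N$ and $\epsilon(p)=-1$. Since $L_p$ is unimodular, $V_0\otimes\mathbb Q_p$ is the unramified norm form. Its nonzero values have even valuation. Therefore $a_{\beta,\chi}(pk)=0$ whenever $p\nmid k$.

So the Hecke translate $T_p\,g_{\beta,\chi}$ is supported on exponents divisible by $p$. As $p$ does not divide the level, it vanishes [Mi, Thm. 4.6.8]. If some $g_{\beta,\chi}$ were nonzero, there would be a newform of weight 2 with $\lambda(p)=0$ for all such $p$. This contradicts (CM). By (3.1), $g=0$. ∎

## 6. Proofs of the main results

### Proof of Theorem C

The implication (1)⇒(2) is clear, and (4)⇒(1) is Borcherds' theorem. Propositions 5.2(a) and 5.3 give (2)⇒(3).

Assume (3). By Lemma 2.1, $S^+$ is the common kernel of the rational linear forms $\langle t_i,\cdot\rangle$, $i\notin R$, on the finite-dimensional space $S$. So there is a finite rational combination $c'$ of these $t_i$ such that $\langle c-c',\cdot\rangle$ vanishes on $S$. By duality, $c-c'$ is the principal part of some $f\in M^!$ with rational coefficients. Since $Z(c')=0$, we get $Z(f)=Z(c)$. This proves (4).

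Every rational linear form on $S^+$ has the shape $\langle c,\cdot\rangle$. Hence the Heegner divisors span a space of dimension $\dim S^+$ modulo $\mathbb Q\omega$. Since $\omega\neq0$, the dimension formula follows.

The Kudla–Millson lift in cohomology [KM] is $g\mapsto(\Theta,g)$, where $\Theta$ is the modular form
$$\Theta=-\omega\,\mathfrak e_0+\sum[Z(m,\beta)]q^m\mathfrak e_\beta$$
with coefficients in $H^2(X_\Gamma,\mathbb C)$. Since $E_L(\tau,0)$ is orthogonal to $S$, we may replace $\Theta$ by the cusp form $\Theta^0=\Theta+\omega E_L(\tau,0)$.

By (5.1), the coefficients of $\Theta^0$ are $[Z(i)]-\delta_L(Z_L(i))\,\omega$. By Lemma 5.1, $\ell(\Theta^0)\in S^+$ for every linear form $\ell$ on $H^2(X_\Gamma,\mathbb C)$. The coefficients span a space of dimension at least $\dim S^+$, so the forms $\ell(\Theta^0)$ fill $S^+$. Thus the kernel of the lift is $(S^+)^\perp$. ∎

### Proof of Theorem A

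For primitive $x\in L'$, the order of $F$ along $x^\perp$ depends only on the index $i$ of $x$. Call it $o(i)$, and put $o(i)=0$ for $i\notin R$. The function $o$ is integral, symmetric and finitely supported. So
$$c(i)=\sum_{d\ge1}\mu(d)\,o(di)$$
is an integral principal part, and $Z(c)=\operatorname{div}F$ by (2.1).

If $F$ has weight $k$, then $[Z(c)]=k\omega$ in $H^2(X_\Gamma,\mathbb Q)$. Theorem C gives $f\in M^!$ with rational coefficients and $Z(f)=\operatorname{div}F$.

The quotient $F/\Psi(f)$ has neither zeros nor poles. Its weight is zero because $\omega\ne0$. A power of it is therefore a holomorphic function on $X_\Gamma$. By (H), the Baily–Borel boundary is empty or has codimension at least 2. So this function extends to a normal projective variety and is constant.

It remains to bound the denominators. Let $S_{\mathbb Z}\subset S$ be the lattice of forms with integral coefficients. The linear forms $\langle t_i,\cdot\rangle$, $i\notin R$, generate a subgroup of finite index $e_L$ in the annihilator of $S^+\cap S_{\mathbb Z}$ in $\operatorname{Hom}(S_{\mathbb Z},\mathbb Z)$. Since $c$ is integral, $\langle c,\cdot\rangle$ lies in this annihilator. So in the proof of Theorem C we can choose $c'$ with $e_Lc'$ integral. If $L$ splits $U$, then $R=I$ and $c'=0$. ∎

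### Proof of Corollary D

Let $G=\operatorname{Spin}(V)$. Choose a compact open subgroup $K=\prod K_p\subset G(\mathbb A_f)$ preserving $\widehat L$, such that $F$ is modular for the image of $\Gamma_1=G(\mathbb Q)\cap K$. By the Remmert–Stein theorem, $\operatorname{div}F$ extends across the Baily–Borel boundary. So it involves only finitely many $\Gamma_1$-orbits of hyperplanes $x^\perp$, with $x\in L$.

We recall the standard fact that $\Gamma_1x=V\cap Kx$. Let $y=hx\in V$ with $h\in K$. The space $V\cap x^\perp$ is indefinite of dimension at least 3, so its spinor norm is surjective [OM, 101:8]. Together with Witt's theorem, this gives $y=\gamma x$ for some $\gamma\in G(\mathbb Q)$. By strong approximation for the stabilizer $G_x$, we can write $\gamma^{-1}h=\gamma'h'$ with $\gamma'\in G_x(\mathbb Q)$ and $h'\in K$. Then $\gamma\gamma'\in\Gamma_1$ maps $x$ to $y$.

Each $K_px$ is open and compact in $\{y\in L_p:Q(y)=Q(x)\}$, and equals this set for almost all $p$. So for all sufficiently divisible $k$, the orbit $\Gamma_1x$ is the set of vectors of norm $Q(x)$ in finitely many cosets of $kL$ in $L$. Hence $\operatorname{div}F$ is a combination of Heegner divisors of $kL$, and Theorem A applies to $kL$. ∎

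### Proof of Theorem B

Here $L'=\frac12L$, $|A|=2^{28}$ and $\kappa=14$. The form $\Phi_{12}$ has simple zeros exactly on the hyperplanes orthogonal to the roots of $II_{26,2}$ [Bo95]. So $\operatorname{div}\Phi_{12}=Z(c_0)$, where $c_0$ is the indicator function of $\{i\in I:|i|=\frac12\}$.

**Step 1: integral principal parts with this divisor.** For integers $m\ge1$ put
$$s_m=\mathbf 1_{(m,0)}-\sum_{j\in I,\ |j|=m/4}\mathbf 1_j .$$
Since $L=2L'$, we have $Z(s_m)=0$.

Every $(m,\beta)\in I$ with $\beta\ne0$ lies in $R$. To see this, let $Q_0$ be the form of $II_{26,2}$ and let $y$ be a vector of that lattice not divisible by 2. By Hensel's lemma, $z\mapsto Q_0(y+2z)$ takes all values in $Q_0(y)+2\mathbb Z_2$. The local criterion in the proof of Lemma 2.2 now applies.

Let $c$ be an integral principal part with $Z(c)=Z(c_0)$. Subtract integer multiples of the $s_m$ from $c-c_0$, beginning with the largest $m$, until the remainder is supported on indices with $\beta\neq0$. These indices lie in $R$, and the remainder has divisor zero. Applying (2.1) to an index of maximal norm in its support shows that the remainder is zero. Thus
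$$c=c_0+\sum_m k_ms_m\qquad\text{with }k_m\in\mathbb Z. \tag{6.1}$$

**Step 2: an obstruction modulo 3.** The representation $\rho_L$ factors through $\mathrm{SL}_2(\mathbb F_2)$. The linear form $w\mapsto w_0$ is $\Gamma_0(2)$-invariant, so it induces an equivariant map
$$\mathbb C[A]\to\operatorname{Ind}_{\Gamma_0(2)}^{\mathrm{SL}_2(\mathbb Z)}\mathbf 1 .$$
This map is onto, because the linear forms $w_0$, $\sum w_\beta$ and $\sum(-1)^{2Q(\beta)}w_\beta$ are independent. It therefore has an equivariant section. So every cusp form of weight 14 for $\Gamma_0(2)$ is the component $g_0$ of some $g\in S$.

Let $H(\tau)=2E_2(2\tau)-E_2(\tau)$, where $E_2=1-24q-\cdots$. This is a form of weight 2 for $\Gamma_0(2)$, with
$$H\equiv1\pmod{24},\qquad \tau^{-2}H(-1/\tau)=-\tfrac12H(\tau/2).$$
Choose $g\in S$ with $g_0=\Delta(2\tau)H(\tau)=\sum a_0(k)q^k$. Then
$$\sum_\beta g_\beta(\tau)=2^{14}\tau^{-14}g_0(-1/\tau)=-2\,(\Delta H)(\tau/2)=:\sum_k a_1(k)q^{k/2}.$$
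Modulo 3 we have $\sum a_0(k)q^k\equiv\Delta(2\tau)$ and $\sum a_1(k)q^k\equiv\Delta(\tau)$. With $a_1(m/2)=0$ for odd $m$, this gives
$$\langle s_m,g\rangle=a_0(m)-a_1(m/2)\equiv0\pmod 3,\qquad\langle c_0,g\rangle=a_1(1)=-2 .$$
By (6.1), $\langle c,g\rangle\equiv1\pmod3$. In particular $\langle c,g\rangle\ne0$, so by duality $c$ is not the principal part of any $f\in M^!$. ∎
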